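\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\cp}{\mathcal P}
\newcommand{\cu}{\mathcal U}
\newcommand{\ce}{\mathcal E}
\newcommand{\cl}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\Nm}{\mathrm N}
\newcommand{\mf}{\mathfrak}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\title{Diophantine Approximation with Primes:\\ An Asymptotic Formula up to the Exponent $\frac13$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

For real $y$ write $\|y\|=\min_{l\in\Z}|y-l|$. If $\alpha$ is irrational and $0<\tau<1$, one expects that
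\begin{equation}\label{expected}
\#\{p\le x:\|p\alpha\|\le x^{-\tau}\}\sim 2x^{-\tau}\pi(x)
\end{equation}
along a suitable sequence of $x$. Vinogradov \cite{vin} established this for $\tau<\frac15$, and Vaughan \cite{vau} reached $\tau<\frac14$ in 1977. The later advances gave up the asymptotic formula in exchange for a larger exponent. Harman \cite{har83,har96} obtained lower bounds for $\tau<\frac3{10}$ and $\tau<\frac7{22}$, Jia \cite{jia} for $\tau<\frac9{28}$, Heath-Brown and Jia \cite{hbj} for $\tau<\frac{16}{49}$, and Matom\"aki \cite{mat} for $\tau<\frac13$. All of these use a sieve which discards the sums that cannot be evaluated, and the last two rely on Kloosterman sums. Irving \cite{irv} reached $\tau<\frac8{23}$ with products of two primes in place of primes.

The Generalised Riemann Hypothesis (GRH) yields asymptotic formulae of this kind for $\tau<\frac13$; see \cite[Section 2]{bm}. Leung and Sachpazis \cite{ls} recently obtained the same range on assuming an exceptional zero. We know of no unconditional extension of Vaughan's range in the literature. (The new exponential sum bound of Maynard, Pandey and Radziwi\l\l\ \cite{mpr}, applied to each Fourier coefficient separately, gives $\tau<\frac5{24}$.) We shall prove (\ref{expected}) unconditionally for every $\tau<\frac13$, with a power saving. In particular this gives a new proof of Matom\"aki's theorem, without Kloosterman sums or numerical integration.

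The problem has also been studied over number fields, where even the existence of solutions was known only in a smaller range. Harman \cite{har19} obtained the exponent $\frac7{22}$ for Gaussian primes, and Baier, Mazumder and Technau \cite{bmt} extended this to quadratic fields of class number one. Baier, Das and Molla \cite{bdm} reached $\frac13$ for quadratic fields under GRH and raised the question of higher degrees. Our method gives $\frac13$ unconditionally in every number field.

We treat all fields at once. A reader interested only in (\ref{expected}) may take $K=\Q$, $V=\R$ and $d=1$ throughout. Let $K$ have degree $d$ and ring of integers $\co$, and put $V=K\otimes\R$. The $d$ embeddings of $K$ in $\mathbb C$ extend to maps $y\mapsto y^{(i)}$ on $V$. We set
$$|y|=\max_i|y^{(i)}|,\qquad \Nm y=\prod_i|y^{(i)}|,\qquad \|y\|=\min_{l\in\co}|y-l|.$$
Normalise the measure on $V$ so that $V/\co$ has volume $1$, and let $c_K$ be the volume of $\{|y|\le1\}$. Thus $c_\Q=2$. Let $\mathbb P$ be the set of prime elements of $\co$, and let $\Pi(x)$ count those with $|p|\le x$. For $\alpha\in V$ we consider
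$$\ca=\{n\in\co:|n|\le x,\ \|n\alpha\|\le\delta\}.$$

\begin{thm}\label{mainthm}
Fix $K$ and $0<\tau<\frac13$. There is an $\eta>0$ with the following property. Let $x^{-\tau}\le\delta\le\frac13$, put $q=(x/\delta)^{1/2}$, and suppose that
\begin{equation}\label{dio}
\|n\alpha\|\ge x^{-\eta}q^{-1}\quad\text{for all }n\in\co\text{ with }0<|n|\le x^{-\eta}q.
\end{equation}
Then
$$\#(\ca\cap\mathbb P)=c_K\delta^d\,\Pi(x)+O_{K,\tau}\big((\delta x)^dx^{-\eta}\big).$$
\end{thm}

The main ingredient is Theorem \ref{typeii}, a Type II estimate with arbitrary coefficients which holds as soon as both variables are a little longer than $1/\delta$. Theorem \ref{mainthm} has the following consequences.

\begin{thm}\label{rational}
For each $0<\tau<\frac13$ there is an $\eta>0$ such that, if $(a,q)=1$, $|\alpha-a/q|\le q^{-2}$ and $x=q^{2/(1+\tau)}$, then
$$\#\{p\le x:\|p\alpha\|\le x^{-\tau}\}=2x^{-\tau}\pi(x)+O_\tau(x^{1-\tau-\eta}).$$
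If $\alpha$ is a real algebraic irrational, the formula holds for all $x\ge2$, with an implied constant depending also on $\alpha$.
\end{thm}

Call $\alpha\in V$ \emph{irrational over $K$} if no $\gamma\in K$ has $\gamma^{(i)}=\alpha^{(i)}$ for more than $d/2$ values of $i$. For $d\le2$ this just says that $\alpha\notin K$.

\begin{thm}\label{fields}
Let $K$ be any number field, let $\alpha$ be irrational over $K$, and let $0<\tau<\frac13$. Then infinitely many principal prime ideals have a generator $p$ such that, for some $l\in\co$,
$$\Big|\alpha-\frac lp\Big|\le(\Nm p)^{-(1+\tau)/d}.$$
\end{thm}

The case $d=2$ removes GRH from both main theorems of \cite{bdm}. Our argument does not reach $\tau=\frac13$, so it does not count the $3$-digit palindromes considered in \cite{irv}. Nor does it apply to $\|p\alpha+\beta\|$ with a general shift $\beta$.

\section{Notation and Useful Results}

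We may assume that $x$ is large. Fix $0<\sigma\le\frac1{12}$ with $\tau\le\frac13-2\sigma$, and put $z=(x\delta)^{1/2}$. Then $x=qz$, $z=q\delta$ and
\begin{equation}\label{sizes}
\delta\ge x^{-1/3+2\sigma},\qquad z\ge x^{1/3+\sigma},\qquad q\le x^{2/3-\sigma},\qquad z^2\ge qx^{3\sigma}.
\end{equation}
Let $E=x^\eta$, where $\eta$ will be sufficiently small in terms of $K$ and $\sigma$. Implied constants may depend on $K,\sigma,\eta$. We write $A\lesssim B$, or $A=O^*(B)$, if $A\ll E^CB$ for some $C$ depending only on $K$ and $\sigma$. It is important that $C$ does not depend on $\eta$. Fixed powers of $\log x$ are $\lesssim1$.

Put $\langle y\rangle=\min_i|y^{(i)}|$, and call $y$ \emph{balanced} if $\langle y\rangle\asymp|y|$. We use the following standard facts.
\begin{enumerate}
\item Every nonzero fractional ideal $\mf a$ contains a $\gamma\ne0$ with $|\gamma|\ll(\Nm\mf a)^{1/d}$. On multiplying by such an element of $\mf a^{-1}$, we see that $\mf a$ has $O(T^d/\Nm\mf a)$ nonzero elements with $|n|\le T$.
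\item Every nonzero principal fractional ideal has a balanced generator.
\item An integral ideal has $O((\log x)^d)$ generators of size at most $x^{O(1)}$. Hence a nonzero $n\in\co$ with $|n|\le x^{O(1)}$ has $\lesssim1$ divisors $m$ with $|m|\le x^{O(1)}$.
\item For large $P$, there are $\asymp P^d/\log P$ principal prime ideals with norm in $(P^d,2P^d]$. We let $\cp(P)$ consist of one balanced generator of each.
\end{enumerate}

We shall count lattice points in $V$, and in $V^2$ with the norm
$$|(n,y)|_q=\max(|n|/q,\ q|y|).$$
The unit ball of this norm has volume $c_K^2$, whatever the value of $q$. A lattice has \emph{mesh} at most $B$ if its vectors of length at most $B$ span the ambient real space.

\begin{lem}\label{count}
Let $\cl$ be a lattice of mesh at most $B$ in one of these two spaces, and let $g$ be the dimension. Suppose that $G$ vanishes outside the ball of radius $Z\ge B$ about the origin and has Lipschitz constant at most $A/Z$. Then, for any $v_0$,
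$$\sum_{v\in v_0+\cl}G(v)=\frac1{\det\cl}\Big(\int G+O(ABZ^{g-1})\Big).$$
\end{lem}
\begin{proof}
Every point lies within $gB$ of $\cl$, so $\cl$ has a fundamental domain $\mathcal F$ in the ball of radius $gB$. On $v+\mathcal F$ we have $G=G(v)+O(AB/Z)$. Integrate this and sum over $v$. The translates which meet the support of $G$ have total volume $O(Z^g)$.
\end{proof}

A character modulo $r\in\co$, or modulo an ideal, is a character of the group of reduced residues, extended by zero. There are $\varphi(r)$ of them. If $h$ is a fixed positive integer coprime to $r$, we extend $\chi$ to $h^{-1}\co$ by $\chi(m)=\chi(hm)/\chi(h)$.

\begin{lem}\label{meanvalue}
Suppose that $\langle r\rangle\asymp|r|\asymp R$ and $T\gg R$. If $c_m\lesssim1$ is supported on $m\in h^{-1}\co$ with $|m|\lesssim T$, then
$$\sum_{\chi\bmod r}\Big|\sum_mc_m\chi(m)\Big|^2\lesssim T^{2d}.$$
\end{lem}
\begin{proof}
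Each class modulo $r$ contains $\lesssim(T/R)^d$ of the numbers $hm$. By orthogonality the left side is $\lesssim\varphi(r)^2(T/R)^{2d}$, and $\varphi(r)\ll R^d$.
\end{proof}

Finally, a unitary character $\psi$ of $V^\times$ is a product, over the infinite places, of factors $|y^{(i)}|^{\sqrt{-1}\,t_i}(y^{(i)}/|y^{(i)}|)^{k_i}$. Here $t_i\in\R$ and $k_i\in\Z$, with $k_i\in\{0,1\}$ at a real place. The \emph{height} of $\psi$ is the largest of the $|t_i|$ and $|k_i|$.

\section{Reduction of the Problem}

Consider
$$\Gamma=\{(n,n\alpha-l):n,l\in\co\}\subset V^2.$$
This is an $\co$-module and a lattice of determinant $1$. We write its elements as $\bv=(n,y)$. Since $\delta<\frac12$, the elements of $\ca$ correspond bijectively to the $\bv\in\Gamma$ with $|\bv|_q\le z$.

\begin{lem}\label{gamma}
The lattice $\Gamma$ has mesh $\lesssim1$. For any nonzero ideal $\mf f\subseteq\co$ and any $T\ge1$,
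\begin{align}
\#\{\bv\in\Gamma:|\bv|_q\le T,\ n\in\mf f\}&\lesssim T^{2d}\big(T^{-1}+(\Nm\mf f)^{-1/(2d)}\big),\label{first}\\
\#\{\bv\in\mf f\Gamma:0<|\bv|_q\le T\}&\lesssim T^{2d}(\Nm\mf f)^{-2}.\label{both}
\end{align}
\end{lem}
\begin{proof}
By (\ref{dio}), every nonzero vector of $\Gamma$ has length at least $1/E$. Minkowski's second theorem then bounds the mesh by $O(E^{2d-1})$.

The condition $n\in\mf f$ defines a sublattice of index $\Nm\mf f$. Its successive minima $\lambda_i$ are at least $1/E$, and the largest is $\gg(\Nm\mf f)^{1/(2d)}$. It has $\ll\prod_i(1+T/\lambda_i)$ points of length at most $T$, which gives (\ref{first}).

For (\ref{both}), multiply by a nonzero $\gamma\in\mf f^{-1}$ with $|\gamma|\ll(\Nm\mf f)^{-1/d}$. This maps $\mf f\Gamma$ injectively into $\Gamma$, and $\Gamma$ has $O((ET')^{2d})$ nonzero vectors of length at most $T'$, for any $T'>0$.
\end{proof}

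\begin{defn}
Let $W:V\to[0,1]$ be smooth and supported where $\langle t\rangle\ge1/E$ and $|t|\le1$. We require that $W(t)=1$ when $\langle t\rangle\ge2/E$ and $|t|\le1-1/E$, and that the derivatives of order $i$ are $O_i(E^i)$. Put
$$F(n,y)=\frac{W(n/x)W(y/\delta)}{\log\Nm n},$$
$$\Phi(n)=\sum_{l\in\co}F(n,n\alpha-l),\qquad\Phi_0(n)=\int_VF(n,y)\,dy,\qquad\Delta=\Phi-\Phi_0.$$
\end{defn}

We have $0\le F\le1$, and Lemma \ref{count} applies to $F$ with $Z=z$ and $A\ll E$. Let $\Lambda(n)$ denote the von Mangoldt function of the ideal $(n)$.

\begin{lem}\label{reduce}
All but $O(z^{2d}/E)$ elements of $\ca$ satisfy $\langle n\rangle\ge x/E$. Moreover
$$\#(\ca\cap\mathbb P)-c_K\delta^d\,\Pi(x)=\sum_n\Lambda(n)\Delta(n)+O(z^{2d}/E).$$
\end{lem}
\begin{proof}
Let $G^+(\bv)$ equal $1$ for $|\bv|_q\le z$ and decrease linearly to $0$ at $|\bv|_q=z(1+1/E)$. The nonnegative function $G^+(\bv)-W(n/x)W(y/\delta)$ has integral $O(z^{2d}/E)$. By Lemma \ref{count}, its sum over $\Gamma$ is
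$$O(z^{2d}/E)+O^*(z^{2d-1})\ll z^{2d}/E.$$
This proves the first claim, and allows us to replace $\mathbf 1_\ca(n)$ by $\Phi(n)\log\Nm n$. The same argument in $V$, with $\int W=c_K+O(1/E)$, allows us to replace $c_K\delta^d\mathbf 1_{|n|\le x}$ by $\Phi_0(n)\log\Nm n$. Finally, only $\lesssim x^{d/2}$ elements with $|n|\le x$ generate a proper power of a prime ideal. These are negligible since $z^{2d}\ge x^{2d/3}$.
\end{proof}

\section{Type I Sums}

Our Type II range is so wide that a Type I estimate of level $x^{d/3}$ will suffice. As in \cite{irv}, we obtain it by counting lattice points.

\begin{thm}\label{typei}
If $\mf m$ is a nonzero ideal with $\Nm\mf m\le x^{d/3}$, and $i\in\{0,1\}$, then
$$\sum_{n\in\mf m}\Delta(n)(\log\Nm n)^i\lesssim\frac{z^{2d}x^{-\sigma}}{\Nm\mf m}.$$
\end{thm}
\begin{proof}
Choose a nonzero $\gamma\in\mf m$ with $|\gamma|\ll x^{1/3}$. The lattice $\{\bv\in\Gamma:n\in\mf m\}$ has determinant $\Nm\mf m$. It contains $\gamma\Gamma$, so its mesh is $\lesssim x^{1/3}\le zx^{-\sigma}$. Lemma \ref{count} gives
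$$\sum_{n\in\mf m}\Phi(n)(\log\Nm n)^i=\frac1{\Nm\mf m}\Big(\iint F(n,y)(\log\Nm n)^i\,dn\,dy+O^*(z^{2d}x^{-\sigma})\Big).$$
The same formula holds for $\Phi_0$, by Lemma \ref{count} for the lattice $\mf m\subset V$ with $Z=x$, $A\lesssim\delta^d$ and $B\ll x^{1/3}$. The theorem follows on subtracting.
\end{proof}

\section{Type II Sums}

\begin{thm}\label{typeii}
There is a $\nu>0$, depending only on $K$ and $\sigma$, for which the following holds. Let $\mf c$ be a fixed nonzero fractional ideal, and suppose that
$$M_1M_2\asymp x,\qquad M_1,M_2\gg x^{2\sigma}/\delta.$$
Then, for any complex coefficients $\beta_1,\beta_2$ bounded by $1$,
$$\twosum{m_1\in\mf c}{0<|m_1|\le M_1}\ \twosum{m_2\in\mf c^{-1}}{0<|m_2|\le M_2}\beta_1(m_1)\beta_2(m_2)\Delta(m_1m_2)\lesssim z^{2d}x^{-\nu}.$$
\end{thm}

We may take $\sigma$ as small as we please, so for $K=\Q$ and $\delta=x^{-\tau}$ this covers $x^{\tau+\epsilon}\le M_2\le x^{1-\tau-\epsilon}$. Vaughan's method \cite{vau} leaves out the interval $[x^{1-2\tau},x^{2\tau}]$, which is almost the whole of this range when $\tau$ is near $\frac13$.

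We describe the idea for $K=\Q$. A good approximation $a/r$ to $\alpha$ turns the condition $m_1m_2\in\ca$ into a congruence $-am_1m_2\equiv k\pmod r$, with $k$ of size about $r\delta$. Suppose that $k$ had complementary factors of sizes at least $r/M_1$ and $r/M_2$. Cauchy's inequality and orthogonality would then bound the resulting character sum by roughly the size of the main term. There is room for such factors when $x\delta>r$, and for $r$ near $q$ this is the condition $\tau<\frac13$. The surplus can be spent on one more small prime factor of $k$, which provides a saving.

In general $k$ has no such factorisation. The new point is to use many fractions $a/r$ at once. The values of $k$ which two of them attach to an element of $\ca$ behave independently. A weight which forces the factorisation therefore becomes almost constant when it is averaged over the fractions, and so it can be inserted without altering the sum.

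The tools are familiar. The variance calculation is of the kind introduced by Tur\'an \cite{tur}. Taking a saving from a short sum over primes, and controlling the exceptions through a high power of that sum, is a device used by Matom\"aki and Radziwi\l\l\ \cite{mr}. We count the exceptions by the Hal\'asz--Montgomery method \cite{mon}, and discard moduli divisible by an exceptional conductor as in \cite{agp}.

By symmetry we may assume that $M_1\ge M_2$. Put
$$L=x^\sigma,\qquad R=qL,\qquad H=zL,$$
$$P_1=x^{\sigma/4},\qquad P_2=\min\Big(\frac{M_2\delta}{P_1},\,x^{1/6}\Big),\qquad D=P_1P_2,$$
and write $\cp_i=\cp(P_i)$. Then $P_2\gg x^{7\sigma/4}$, and
\begin{equation}\label{lengths}
M_1P_2\gg R,\qquad M_2H/D\ge R,\qquad D^2\le zx^{-\sigma/2}.
\end{equation}
Indeed $M_1P_2\gg\min(z^2/P_1,x^{2/3})\ge qL$ by (\ref{sizes}). The second inequality follows from $D\le M_2\delta$, and the third from $D\le x^{1/6+\sigma/4}$.

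\subsection{Choosing the Moduli}

Let $j=\lceil16/\sigma\rceil$ and suppose that $0<2j\nu\le\frac12$. Call a nonprincipal primitive character $\chi$ \emph{exceptional} if its conductor has norm at most $x^d$ and
$$\Big|\sum_{p\in\cp_1}\chi(p)\psi(p)\Big|\ge P_1^dx^{-\nu}$$
for some $\psi$ of height at most $x$.

\begin{lem}\label{exceptional}
There are $O(x^{2j\nu})$ exceptional characters.
\end{lem}
\begin{proof}
List them as $\chi_1,\dots,\chi_J$, with conductors $\mf f_i$ and corresponding characters $\psi_i$. Put $Z=P_1^j\ge x^4$. Let $c_n$ be the number of ways to write $n$ as an ordered product of $j$ elements of $\cp_1$. Then $c_n\le j!$, and $c_n=0$ unless $\langle n\rangle\asymp|n|\asymp Z$. For suitable $\epsilon_i$ of modulus $1$,
$$JZ^dx^{-j\nu}\le\sum_nc_n\sum_i\epsilon_i\chi_i(n)\psi_i(n).$$
Choose a fixed smooth $G\ge0$, compactly supported in $V^\times$, with $G(n/Z)\ge1$ whenever $c_n\ne0$. By Cauchy's inequality,
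$$J^2Z^{2d}x^{-2j\nu}\ll Z^d\sum_{i,i'}\Big|\sum_nG(n/Z)\,\psi_i\overline{\psi_{i'}}(n)\,\chi_i\overline{\chi_{i'}}(n)\Big|.$$
When $i=i'$ the inner sum is $O(Z^d)$. Otherwise $\chi_i\overline{\chi_{i'}}$ is nonprincipal modulo $\mf f_i\mf f_{i'}$, an ideal of mesh $O(x^2)$. Apply Lemma \ref{count} to each residue class, with $A\ll x$. The main terms cancel, and the errors total $O(x^3Z^{d-1})=O(Z^d/x)$. Hence $J^2x^{-2j\nu}\ll J+J^2/x$, which proves the lemma.
\end{proof}

Let $\mathcal B$ be the set of $(r,s)\in V^2$ such that, for every $i$,
$$qL\le|r^{(i)}|\le2qL,\qquad4EL/q\le|s^{(i)}|\le8EL/q.$$
We write a vector of $\Gamma\cap\mathcal B$ as $\bu=(r,s)$, where $s=r\alpha-a$ and $a\in\co$.

\begin{lem}\label{moduli}
There are $\rho,\nu>0$, depending only on $K$ and $\sigma$, and a set $\cu\subseteq\Gamma\cap\mathcal B$ with $\#\cu\gg L^{2d}(\log x)^{-d}$, such that every $\bu\in\cu$ has the following properties.
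\begin{enumerate}
\item No rational prime below $Y=x^\rho$ divides $\Nm r$.
\item We have $r\co+a\co=\co$.
\item For every nonprincipal $\chi$ modulo $r$, and every $\psi$ of height at most $x$,
$$\sum_{p\in\cp_1}\chi(p)\psi(p)\ll P_1^dx^{-\nu}.$$
\end{enumerate}
Furthermore $Y\le L^{1/4}$ and $x^\nu\le Y^{1/(2d)}$, so that $\nu\le\sigma/8$.
\end{lem}
\begin{proof}
We use the fundamental lemma of the sieve \cite[Lemma 6.3]{ik} in the following form. Suppose that a nonnegative sequence has mass $\theta(e)X+\mathcal R_e$ on the multiples of each squarefree $e$. Suppose also that $\theta$ is multiplicative, with $0\le\theta(\ell)\le1-(1-1/\ell)^d$ at primes $\ell$. Then the mass on integers with no prime factor below $Y$ is at least
$$cX(\log Y)^{-d}-\sum_{e\le Y^b}|\mathcal R_e|,$$
where $c>0$ and $b\ge1$ depend only on $d$.

Take $0\le G\le1$ supported on $\mathcal B$, with $X=\int G\gg L^{2d}$ and Lipschitz constant $O(1/L)$. We sift the integers $\Nm r$, with $\bu\in\Gamma$ weighted by $G(\bu)$. The condition $e\mid\Nm r$ selects a proportion $\theta(e)$ of the cosets of $e\Gamma$, where $\theta$ is multiplicative and
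$$1-\theta(\ell)=\prod_{\mf p\mid\ell}(1-1/\Nm\mf p)\ge(1-1/\ell)^d.$$
For $e\le L^{1/4}$, Lemma \ref{count} gives $\mathcal R_e\lesssim eL^{2d-1}$. On taking $Y=L^{1/(4b)}$ we therefore find $\gg L^{2d}(\log x)^{-d}$ vectors with property 1.

If such a vector fails property 2, it lies in $\mf p\Gamma$ for a prime ideal with $\Nm\mf p\ge Y$. By (\ref{both}), there are $\lesssim L^{2d}/Y$ of these vectors. We remove them.

Define $\nu$ by $x^{2j\nu}=Y^{1/(4d)}$, and remove also those $\bu$ for which $r$ is divisible by the conductor of an exceptional character. By property 1, such a conductor has norm at least $Y$. Lemma \ref{exceptional} and (\ref{first}) show that we remove
$$\lesssim Y^{1/(4d)}L^{2d}Y^{-1/(2d)}=L^{2d}Y^{-1/(4d)}$$
vectors. Both losses are negligible when $\eta$ is small.

For a remaining vector, a nonprincipal $\chi$ modulo $r$ is induced by a primitive character which is not exceptional. The two characters differ at $O(1)$ elements of $\cp_1$, since $\Nm r\le x^d$. This gives property 3.
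\end{proof}

\subsection{Inserting a Factorable Weight}

For $\bu=(r,r\alpha-a)\in\cu$ and $\bv=(n,y)=(n,n\alpha-l)\in\Gamma$ define
$$k_\bu(\bv)=sn-ry=rl-an.$$
By property 2, this is an $\co$-linear map of $\Gamma$ onto $\co$. At any point $(n,y)\in V^2$ in the support of $F$ we have $\langle sn\rangle\ge4H$, $|sn|\le8EH$ and $|ry|\le2H$. Thus
\begin{equation}\label{ksize}
2H\le\langle sn-ry\rangle\le|sn-ry|\le10EH.
\end{equation}
Let $\ce=\{p_1p_2:p_1\in\cp_1,\ p_2\in\cp_2\}$, and put
$$\omega=\sum_{e\in\ce}\frac1{\Nm e}\gg(\log x)^{-2},\qquad w(k)=\frac1\omega\#\{e\in\ce:e\mid k\}.$$
By (\ref{ksize}), $w(k_\bu(\bv))\lesssim1$ on the support of $F$.

\begin{lem}\label{variance}
We have
$$\sum_{\bv\in\Gamma}F(\bv)\Big(\frac1{\#\cu}\sum_{\bu\in\cu}w(k_\bu(\bv))-1\Big)^2\lesssim z^{2d}x^{-\sigma/4}.$$
\end{lem}
\begin{proof}
Let $I=\int F\ll z^{2d}$. Suppose that $e$ is $1$, or belongs to $\cp_1$, $\cp_2$ or $\ce$. The condition $e\mid k_\bu(\bv)$ defines a sublattice of index $\Nm e$ containing $e\Gamma$. By Lemma \ref{count} and (\ref{lengths}),
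\begin{equation}\label{single}
\sum_{e\mid k_\bu(\bv)}F(\bv)=\frac{I+O^*(z^{2d}x^{-\sigma/2})}{\Nm e}.
\end{equation}
In particular, both $\sum F(\bv)$ and $\sum F(\bv)w(k_\bu(\bv))$ equal $I+O^*(z^{2d}x^{-\sigma/2})$.

Now take $\bu,\bu'\in\cu$ and put $t=k_\bu(\bu')$, so that $|t|\lesssim L^2$. If $t=0$, property 2 shows that $\bu'=\gamma\bu$ for a unit $\gamma$, and $|\gamma|\le2$ by the definition of $\mathcal B$. There are only $O(\#\cu)$ such pairs, so together they contribute $\lesssim z^{2d}/\#\cu$.

Suppose that $t\ne0$. We claim that
\begin{equation}\label{pair}
\sum_\bv F(\bv)w(k_\bu(\bv))w(k_{\bu'}(\bv))=I+O^*(z^{2d}x^{-\sigma/4}).
\end{equation}
The map $(k_\bu,k_{\bu'})$ sends $\bu'$ to $(t,0)$ and $\bu$ to $(0,-t)$, so its image contains $t\co^2$. If $e,e'\in\ce$ are both coprime to $t$, it therefore maps $\Gamma$ onto $\co/e\co\times\co/e'\co$. The kernel has index $\Nm(ee')$ and contains $ee'\Gamma$, so its mesh is $\lesssim D^2$. Hence
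$$\twosum{e\mid k_\bu(\bv)}{e'\mid k_{\bu'}(\bv)}F(\bv)=\frac{I+O^*(z^{2d}x^{-\sigma/2})}{\Nm e\,\Nm e'}.$$
For the other pairs $(e,e')$, one of the $O(1)$ divisors $p$ of $t$ in $\cp_1\cup\cp_2$ divides $ee'$. These pairs only involve $\bv$ for which such a $p$ divides $k_\bu(\bv)$ or $k_{\bu'}(\bv)$. By (\ref{single}) and the bound $w\lesssim1$, they contribute $\lesssim z^{2d}/P_1$ to the left of (\ref{pair}). They also contribute $\lesssim1/P_1$ to the sum $\omega^{-2}\sum_{e,e'}\Nm(ee')^{-1}=1$. This proves (\ref{pair}). The lemma follows on expanding the square.
\end{proof}

Let $f(n)=\sum_{m_1m_2=n}\beta_1(m_1)\beta_2(m_2)$, with the ranges of Theorem \ref{typeii}. The divisor bound gives $f\lesssim1$. Define
$$S_\bu=\sum_{\bv\in\Gamma}F(\bv)f(n)w(k_\bu(\bv)).$$
Cauchy's inequality and Lemma \ref{variance} show that
\begin{equation}\label{average}
\sum_nf(n)\Phi(n)=\frac1{\#\cu}\sum_{\bu\in\cu}S_\bu+O^*(z^{2d}x^{-\sigma/8}).
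\end{equation}

\subsection{The Principal Character}

Fix $\bu\in\cu$. For each $n$, the map $l\mapsto k=rl-an$ is a bijection from $\co$ to the class of $-an$ modulo $r$. Therefore
$$S_\bu=\twosum{n,k}{k\equiv-an\ (\mathrm{mod}\ r)}f(n)w(k)G(n,k),\qquad G(n,k)=F\Big(n,\frac{sn-k}r\Big).$$
By property 1, $r$ has $O(1)$ prime ideal factors, each of norm at least $Y$. It follows from (\ref{first}) that the $n$ not coprime to $r$ contribute $\lesssim z^{2d}Y^{-1/(2d)}$. Since $a$ is coprime to $r$, we obtain
\begin{equation}\label{characters}
S_\bu=\frac1{\varphi(r)}\sum_{\chi\bmod r}\overline\chi(-a)T(\chi)+O^*(z^{2d}x^{-\nu}),
\end{equation}
where
$$T(\chi)=\sum_{n,k}f(n)\overline\chi(n)w(k)\chi(k)G(n,k).$$
We also have
\begin{equation}\label{phi}
\varphi(r)=(1+O(1/Y))\Nm r\asymp R^d,\qquad xH/R=z^2.
\end{equation}

\begin{lem}\label{principal}
The principal character $\chi_0$ satisfies
$$\frac{T(\chi_0)}{\varphi(r)}=\sum_nf(n)\Phi_0(n)+O^*(z^{2d}x^{-\nu}).$$
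\end{lem}
\begin{proof}
On the support of $G$ we have $0<|n|\le x$ and $0<|k|\lesssim H$. Only $\lesssim(xH)^d/Y$ such pairs have $nk$ not coprime to $r$. We may therefore drop $\chi_0$, with an error $O^*((xH)^d/Y)$.

For fixed $n$ and $e\in\ce$, apply Lemma \ref{count} to the function $k\mapsto G(n,k)$ on the lattice $e\co$. Here $Z=10EH$, $A\lesssim1$ and $B\ll D$, and the integral is $\Nm r\,\Phi_0(n)$. Summing over $e$ gives
$$\sum_kw(k)G(n,k)=\Nm r\,\Phi_0(n)+O^*(DH^{d-1}).$$
As $D/H\le x^{-\sigma}$, the lemma follows on summing over $n$ and using (\ref{phi}).
\end{proof}

\subsection{The Remaining Characters}

\begin{lem}\label{nonprincipal}
We have
$$\frac1{\varphi(r)}\sum_{\chi\ne\chi_0}|T(\chi)|\lesssim z^{2d}x^{-\nu}.$$
\end{lem}
\begin{proof}
Open the weight $w$ by writing $k=p_1p_2k_0$. By (\ref{ksize}), we may impose the condition $0<|k_0|\le H_0$ for some $H_0\asymp EH/D$.

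The function $G$ is smooth and compactly supported in $V^\times\times V^\times$. In logarithmic polar coordinates its support has volume $\lesssim1$, and its derivatives of order $i$ are $O_i(E^{2i})$. Here we have used that $|sn|,|k|\ll EH$ and $\langle r\rangle\delta\ge H$. Mellin inversion and integration by parts give
$$G(n,k)=\iint\widetilde G(\psi,\psi')\psi(n)\psi'(k)\,d\psi\,d\psi',$$
where $\iint|\widetilde G|\lesssim1$, and the part of $\iint|\widetilde G|$ in which $\psi'$ has height above $x$ is $\lesssim1/x$. Thus
$$T(\chi)=\frac1\omega\iint\widetilde G(\psi,\psi')B_1B_2Q_0Q_1Q_2\,d\psi\,d\psi',$$
where, for $i=1,2$,
$$B_i=\sum_{m_i}\beta_i(m_i)\overline\chi\psi(m_i),\qquad Q_i=\sum_{p\in\cp_i}\chi\psi'(p),\qquad Q_0=\sum_{0<|k_0|\le H_0}\chi\psi'(k_0).$$
The values $\chi(m_i)$ are defined because $\mf c$ and $\mf c^{-1}$ lie in $h^{-1}\co$ for a fixed integer $h$, which is coprime to $r$ by property 1.

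Fix $\psi$ and $\psi'$. Both $\overline{B_1}Q_2$ and $\overline{B_2}Q_0$ have the form $\sum c_m\chi(m)$, with $c_m\lesssim1$ independent of $\chi$. They are supported on $|m|\lesssim M_1P_2$ and $|m|\lesssim M_2H/D$ respectively. By (\ref{lengths}), Lemma \ref{meanvalue} applies to both, and Cauchy's inequality yields
$$\sum_\chi|B_1Q_2||B_2Q_0|\lesssim(M_1P_2)^d\Big(\frac{M_2H}D\Big)^d\ll\Big(\frac{xH}{P_1}\Big)^d.$$
If $\psi'$ has height at most $x$, property 3 gives $Q_1\ll P_1^dx^{-\nu}$ for all $\chi\ne\chi_0$. For the other $\psi'$ we use $Q_1\ll P_1^d$. Altogether
$$\sum_{\chi\ne\chi_0}|T(\chi)|\lesssim(xH)^dx^{-\nu},$$
and (\ref{phi}) completes the proof.
\end{proof}

\subsection{Completing the Proof of Theorem \ref{typeii}}

By (\ref{characters}) and Lemmas \ref{principal} and \ref{nonprincipal}, we have
$$S_\bu=\sum_nf(n)\Phi_0(n)+O^*(z^{2d}x^{-\nu})$$
uniformly for $\bu\in\cu$. Substituting this into (\ref{average}), and recalling that $\nu\le\sigma/8$, we obtain $\sum_nf(n)\Delta(n)\lesssim z^{2d}x^{-\nu}$. This is the assertion of the theorem.

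\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{mainthm}}

Let $U=x^{d/3}$. On the support of $\Delta$ we have $U<\Nm n\le U^3$. For ideals of norm greater than $U$, Vaughan's identity reads
$$\Lambda=\mu_{\le U}*\log\Nm-(\mu_{\le U}*\Lambda_{\le U})*1+\mu_{>U}*(\Lambda_{>U}*1).$$
Here the convolutions are over ideals, and the subscripts restrict the norm. Insert this into $\sum\Lambda(n)\Delta(n)$. Theorem \ref{typei} handles the first term. It also handles the part of the second in which the argument of $\mu_{\le U}*\Lambda_{\le U}$ has norm at most $U$. Together these contribute $\lesssim z^{2d}x^{-\sigma}$.

What remains splits into $O(\log x)$ sums
$$\sum_n\Delta(n)\sum_{\mf a\mf b=(n)}\gamma_1(\mf a)\gamma_2(\mf b),\qquad\gamma_1,\gamma_2\ll\log x.$$
In each of them $\mf a$ lies in one ideal class and $\Nm\mf a\asymp X^d$, for some $x^{1/3}\le X\le x^{2/3}$. Let $\mf c$ be a fixed representative of the inverse class. For each $\mf a$ choose a balanced generator $m_1$ of $\mf a\mf c$, so that $m_1\in\mf c$ and $|m_1|\asymp X$. The elements $n\in\mf a$ are exactly the products $m_1m_2$ with $m_2\in\mf c^{-1}$, and then $\mf b=m_2\mf c$. If $\Delta(n)\ne0$, we have $|m_2|\ll x/X$.

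After dividing the coefficients by $O(\log x)$, the sum is thus of the form in Theorem \ref{typeii}, with $M_1\asymp X$ and $M_2\asymp x/X$. Both are $\gg x^{1/3}\ge x^{2\sigma}/\delta$. We conclude that
$$\sum_n\Lambda(n)\Delta(n)\ll E^Cz^{2d}x^{-\nu},$$
where $C$ and $\nu$ do not depend on $\eta$. If $\eta\le\nu/(C+1)$, this is $O(z^{2d}/E)$. The theorem now follows from Lemma \ref{reduce}.

\subsection{Proof of Theorem \ref{rational}}

Take $K=\Q$ and $\delta=x^{-\tau}$. In the first case $(x/\delta)^{1/2}=q$, and for $0<|n|\le q/2$ we have
$$\|n\alpha\|\ge\frac1q-\frac{|n|}{q^2}\ge\frac1{2q}.$$
Thus (\ref{dio}) holds when $x$ is large. If $\alpha$ is an algebraic irrational, Roth's theorem gives $\|n\alpha\|\gg_{\alpha,\eta}|n|^{-1-\eta}$, which implies (\ref{dio}) for all large $x$. In either case we apply Theorem \ref{mainthm} and divide by $2$, since the prime elements of $\Z$ come in pairs $\pm p$.

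\subsection{Proof of Theorem \ref{fields}}

Let $\lambda(q)$ be the least value of $|\bv|_q$ for nonzero $\bv\in\Gamma$. We first show that $\lambda(q)$ does not tend to $0$ as $q\to\infty$ through real values.

Suppose that it does. Two vectors of $\Gamma$ with $|\bv|_q<\frac12$ have a determinant $t\in\co$ with $|t|<1$, so $t=0$. For large $q$, these vectors therefore span a single line over $K$. A nonzero vector with $|\bv|_q<\frac12$ keeps this property for nearby $q$, so the line is locally constant, and hence constant. Nonzero vectors with $n=0$ have length at least $q$, so the line is spanned by $(1,\alpha-\gamma)$ for some $\gamma\in K$.

We thus have nonzero $n_q\in\co$ with $|n_q|=o(q)$ and $|n_q(\alpha-\gamma)|=o(1/q)$. As $\alpha$ is irrational over $K$, at least $d/2$ conjugates of $n_q$ are $o(1/q)$. This forces $\Nm n_q\to0$, which is impossible.

There is therefore an unbounded set of $q$ on which $\lambda(q)\gg_\alpha1$. Fix $\tau'$ with $\tau<\tau'<\frac13$. For these $q$ put $x=q^{2/(1+\tau')}$ and $\delta=x^{-\tau'}$. Condition (\ref{dio}) holds for any fixed $\eta>0$ once $q$ is large, and we may assume that $\eta\le\tau'-\tau$.

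Since $\Pi(x)\gg x^d/\log x$, Theorem \ref{mainthm} shows that $\ca$ contains $\gg z^{2d}/\log x$ prime elements. By Lemma \ref{reduce}, one of them has $\langle p\rangle\ge x^{1-\eta}$. For the corresponding $l$ we have
$$\Big|\alpha-\frac lp\Big|\le\delta x^{\eta-1}\le x^{-1-\tau}\le(\Nm p)^{-(1+\tau)/d}.$$
Finally $\Nm p\ge x^{(1-\eta)d}$, so infinitely many prime ideals arise as $q\to\infty$.

\begin{thebibliography}{99}

\bibitem{agp}
W.~R. Alford, A.~Granville and C.~Pomerance.
There are infinitely many Carmichael numbers.
{\em Ann. of Math. (2)}, 139:703--722, 1994.

\bibitem{bdm}
S.~Baier, S.~Das and E.~A. Molla.
Diophantine approximation with prime denominator in quadratic number fields under GRH.
arXiv:2312.02628.

\bibitem{bmt}
S.~Baier, D.~Mazumder and M.~Technau.
On the distribution of $\alpha p$ modulo one in quadratic number fields.
arXiv:2104.13170.

\bibitem{bm}
S.~Baier and E.~A. Molla.
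Diophantine approximation with prime restriction in function fields. With an appendix by A.~Ganguly.
arXiv:2110.00057.

\bibitem{har83}
G.~Harman.
On the distribution of $\alpha p$ modulo one.
{\em J. London Math. Soc. (2)}, 27:9--18, 1983.

\bibitem{har96}
G.~Harman.
On the distribution of $\alpha p$ modulo one. II.
{\em Proc. London Math. Soc. (3)}, 72:241--260, 1996.

\bibitem{har19}
G.~Harman.
Diophantine approximation with Gaussian primes.
{\em Q. J. Math.}, 70:1505--1519, 2019.

\bibitem{hbj}
D.~R. Heath-Brown and C.~Jia.
The distribution of $\alpha p$ modulo one.
{\em Proc. London Math. Soc. (3)}, 84:79--104, 2002.

\bibitem{irv}
A.~J. Irving.
Diophantine approximation with products of two primes.
arXiv:1302.6061.

\bibitem{ik}
H.~Iwaniec and E.~Kowalski.
{\em Analytic Number Theory}.
American Mathematical Society, 2004.

\bibitem{jia}
C.~Jia.
On the distribution of $\alpha p$ modulo one (II).
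{\em Sci. China Ser. A}, 43:703--721, 2000.

\bibitem{ls}
S.-K. Leung and S.~Sachpazis.
Diophantine approximation by primes and Landau--Siegel zeros.
arXiv:2609.30207.

\bibitem{mat}
K.~Matom\"aki.
The distribution of $\alpha p$ modulo one.
{\em Math. Proc. Cambridge Philos. Soc.}, 147:267--283, 2009.

\bibitem{mr}
K.~Matom\"aki and M.~Radziwi\l\l.
Multiplicative functions in short intervals.
{\em Ann. of Math. (2)}, 183:1015--1056, 2016.

\bibitem{mpr}
J.~Maynard, M.~Pandey and M.~Radziwi\l\l.
Exponential sums over primes.
arXiv:2608.14777.

\bibitem{mon}
H.~L. Montgomery.
{\em Topics in Multiplicative Number Theory}.
Lecture Notes in Mathematics 227, Springer, 1971.

\bibitem{tur}
P.~Tur\'an.
On a theorem of Hardy and Ramanujan.
{\em J. London Math. Soc.}, 9:274--276, 1934.

\bibitem{vau}
R.~C. Vaughan.
On the distribution of $\alpha p$ modulo $1$.
{\em Mathematika}, 24:135--141, 1977.

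\bibitem{vin}
I.~M. Vinogradov.
{\em The Method of Trigonometrical Sums in the Theory of Numbers}.
Dover, 2004. Reprint of the 1954 translation.

\end{thebibliography}

\end{document}
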